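# Hilbert's tenth problem for power series and analytic functions in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hilbert's tenth problem is undecidable over the fraction field of every henselian regular local ring of dimension at least two. This includes $k((t_1,\dots,t_n))$ for every field $k$ and every $n\ge2$, and the fraction field of $\mathbb Z_p[[t]]$. We also prove undecidability for entire and for meromorphic functions of $n\geq 2$ complex variables, with coefficients in $\mathbb Z[z_1,z_2]$ and no additional predicate.

## 1. Introduction

Let $F$ be a ring with two distinguished elements $x,y$. *Hilbert's tenth problem* $\mathrm{H10}(F;x,y)$ asks for an algorithm that decides whether a system of polynomial equations with coefficients in $\mathbb Z[x,y]$ has a solution in $F$. We write $k((x,y))$ for the fraction field of $k[[x,y]]$.

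### Previous results

In dimension one, the fields $\mathbb C((x))$ and $\mathbb Q_p$ are decidable (Ax–Kochen [AK], Ershov). In dimension two the following was known.

* Systems of equations over the rings $\mathbb C[[x,y]]$ and $\mathbb F_p[[x,y]]$ are decidable, because strong Artin approximation is effective [La, BDLD]. The full first-order theory of these rings is undecidable (Delon [Del]). Neither result settles the problem for the fraction field, since "$g\ne0$" cannot be expressed by equations in these rings (Moret-Bailly [MB]).
* The problem is undecidable for $\mathbb C(x,y)$ (Kim–Roush [KR]) and, with suitable coefficients, for its finite extensions (Eisenträger [Ei]). Becher, Daans and Dittmann [BDD], extending unpublished work of Demeyer, proved undecidability for function fields of curves over $k((x))$. Daans [Da] treated further large base fields. These results concern function fields and do not cover $k((x,y))$.
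* For entire and meromorphic functions of at least two complex variables, Pheidas and Vidaux [PV] proved undecidability after adding to the language a predicate for evaluation at a place. Without such a predicate, Pasten [Pa] treated rings of holomorphic functions of bounded order.

To my knowledge the problem was open for $\mathbb C((x,y))$, for $\mathbb F_p((x,y))$, and for the entire and the meromorphic functions on $\mathbb C^2$.

### New results

**Theorem A.** *Let $A$ be a henselian regular local ring of dimension at least $2$, and let $x,y$ be part of a regular system of parameters. Then $\mathrm{H10}(\operatorname{Frac}A;x,y)$ is undecidable. Hence the existential theory of $A$ with constants $x,y$ is undecidable.*

There is no hypothesis on the residue field or the characteristic. The theorem applies to formal, convergent and algebraic power series, and to $\mathbb Z_p[[t]]$.

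**Theorem B.** *Let $k\supset\overline{\mathbb Q}$ be a field. Then $\mathrm{H10}(F;x,y)$ is undecidable for every field $F$ with $\overline{\mathbb Q}(x,y)\subset F\subset k((x,y))$.*

**Corollary C.** *Let $n\ge2$. With coefficients in $\mathbb Z[z_1,z_2]$, Hilbert's tenth problem is undecidable for*

1. *the field of meromorphic functions on any nonempty connected open subset of $\mathbb C^n$;*
2. *the ring of entire functions on $\mathbb C^n$.*

*With coefficients in a suitable finitely generated subring, it is also undecidable for the ring of holomorphic functions on any connected Stein manifold of dimension $n$.*

**Corollary D.** *Let $k$ be $\mathbb C$ or a finite field. There is no computable function $b(f,g)$ of polynomials over $\mathbb Z[x,y]$ such that every system $f(Z)=0$, $g(Z)\ne0$ solvable in $k[[x,y]]$ has a solution with $\operatorname{ord}g(Z)\le b(f,g)$.*

We do not show that the evaluation predicate of [PV] is definable. We make no claim about entire functions of one variable.

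### Method

To bound the Artin functions of binomial equations, Rond [Ro] uses Weierstrass preparation to split a multiplicative problem over $k[[x,y]]$ into two parts. The part concerning units is smooth. The part concerning distinguished polynomials is a problem in one variable.

We apply this splitting to a norm equation. The unit is handled by Hensel's lemma, and each distinguished polynomial by a computation in a finite extension of $k((x))$. For general $A$, unique factorization replaces preparation. The result is a diophantine test for integrality (§3). We then determine all rational points of a Tate curve over a two-dimensional ring (§4), and use the test to define multiplication on a quotient $\mathbb Z$ of its group of points (§5). Theorem B has a separate, shorter proof (§6).

Several other ideas are borrowed. Norm forms as tests of integrality go back to J. Robinson and Rumely, and preparation was applied to quadratic forms in [CDLR]. The use of elliptic curves, and of divisibility together with powers of $p$, is due to Denef [De1, De2]. The Artin–Schreier device is due to Pheidas [Ph]. Section 6 adapts the method of [KR, Ei].

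## 2. The reduction

A *formula* will mean an existential formula in the language of rings with constants $x,y$. Such a formula remains true in any larger field.

**Lemma 1.** *Let $F_0\subset K$ be fields containing $x,y$, with $x$ not a square in $K$. Let $G$ be an elliptic curve and $P_1$ a point of $G$, both defined over the subfield generated by $x,y$. Suppose there are a homomorphism $\nu:G(K)\to\mathbb Z$ with $\nu(P_1)=1$ and a formula $\mathrm{Sq}(P,P')$ such that*

* *$\mathrm{Sq}(nP_1,n^2P_1)$ holds in $F_0$ for all $n\in\mathbb Z$;*
* *if $\mathrm{Sq}(P,P')$ holds in $K$, then $\nu(P')=\nu(P)^2$.*

*Then from any diophantine equation $D$ over $\mathbb Z$ one can compute an equation $D^*$ over $\mathbb Z[x,y]$ such that, for every field $F_0\subset F\subset K$, the equation $D$ is solvable in $\mathbb Z$ if and only if $D^*$ is solvable in $F$. In particular $\mathrm{H10}(F;x,y)$ is undecidable.*

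*Proof.* Rewrite $D$ as a system of linear equations and equations $m=n^2$. Replace the unknowns by points of $G$, the constant $1$ by $P_1$, addition by the group law, and squaring by $\mathrm{Sq}$. An integer solution $(n_i)$ gives a solution $(n_iP_1)$ over $F_0$. A solution over $K$ gives an integer solution by applying $\nu$.

To obtain a single equation, replace $g\neq0$ by $gz=1$, disjunctions by products, and $f=g=0$ by $f^2-xg^2=0$. Undecidability follows from the Davis–Putnam–Robinson–Matiyasevich theorem [Ma]. ∎

## 3. A test for integrality

In §§3–5, let $A,x,y$ be as in Theorem A and put $F=\operatorname{Frac}A$. Embed $A_{(x,y)}$ in a complete regular local ring $R$ of dimension two, with maximal ideal $\mathfrak m=(x,y)$ and algebraically closed residue field $k$. Such an $R$ is obtained by a flat extension of the residue field (EGA $0_{\rm III}$, 10.3.1) followed by completion. Put $K=\operatorname{Frac}R$. We will apply Lemma 1 to $F\subset K$.

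Let $v$ be the $\mathfrak m$-adic order valuation of $K$. Its residue field is a rational function field in one variable over $k$.

For a prime element $\pi$, let $v_\pi$ be the $\pi$-adic valuation. Call $\pi\in R$ *transversal* if $(\pi,x)=\mathfrak m$. In that case $R/\pi$ is a discrete valuation ring with uniformizer $x$. Composing $v_\pi$ with its valuation gives a valuation $w_\pi$ with lexicographically ordered value group $\mathbb Z^2$ and $w_\pi(x)=(0,1)$.

Fix $\ell\in\{3,5\}$ invertible in $A$, and let $\xi^\ell=x$. Over $L=F$ or $L=K$, define
$$
I(a,b):\qquad 1-x\,a^{\ell-1}(1+a)\,b^\ell\ \text{ is a norm from } L(\xi).
$$
The norm form in the basis $1,\xi,\dots,\xi^{\ell-1}$ has coefficients in $\mathbb Z[x]$, so $I$ is a formula.

We use one elementary fact. Let $w$ be a valuation of $L$ with $w(x)\notin\ell\,w(L^*)$, and put
$$
\mathcal N_w=x^{\mathbb Z}\,L^{*\ell}\,(1+\mathfrak m_w).
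$$

**(N)** *Every nonzero norm from $L(\xi)$ lies in $\mathcal N_w$. The residue of a $w$-unit in $\mathcal N_w$ is an $\ell$-th power.*

Indeed, $w$ extends uniquely to $L(\xi)$, and the nonzero terms of $\sum_{i<\ell}\gamma_i\xi^i$ have distinct values. So a nonzero element has the form $\gamma_i\xi^i(1+\delta)$ with $w(\delta)>0$, and its norm lies in $\gamma_i^\ell x^i(1+\mathfrak m_w)$. For a unit in $\mathcal N_w$, the exponent of $x$ must be divisible by $\ell$.

**Proposition 2.**

1. *Let $a,b\in F$. Suppose that every valuation ring of $F$ which dominates $A$ and contains $a$ also contains $b$. Then $I(a,b)$ holds in $F$.*
2. *If $I(a,b)$ holds in $K$, $\pi$ is transversal and $v_\pi(a)=2$, then $v_\pi(b)\ge-1$.*
3. *If $I(a,b)$ holds in $K$, $v(a)=0$, and the rational function $\bar a$ has a zero of order exactly $2$, then $v(b)\ge0$.*

*Proof.* Put $g=1-xa^{\ell-1}(1+a)b^\ell$. If $a\neq 0$, then
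$$
g=1-x(ab)^\ell(1+1/a).\tag{1}
$$

*Part 1.* Let $w$ be the lexicographic valuation attached to a regular system of parameters of $A$ that includes $x$. It dominates $A$, has the same residue field as $A$, and $w(x)$ is not divisible by $\ell$.

If $w(a)\ge0$, then $w(b)\ge 0$ and $g\in1+\mathfrak m_w$. If $w(a)<0$, the two terms of (1) have different values, and each nonzero one lies in $\mathcal N_w$ because $\ell$ is odd. In both cases $g\ne0$ and $g\in\mathcal N_w$.

Factor $g$ as a unit times a product of powers of primes of $A$. For $A=k_0[[x,y]]$ this is the Weierstrass factorization, whose primes are $x$ and the irreducible distinguished polynomials in $y$. We treat the primes first and the unit last.

*The primes.* The prime $x$ is the norm of $\xi$. Let $\pi$ be another prime with $v_\pi(g)\ne0$, and put $\kappa=\operatorname{Frac}(A/\pi)$.

Let $\bar V$ be any valuation ring of $\kappa$ dominating $A/\pi$. Its preimage $V\subset A_{(\pi)}$ is a valuation ring of $F$ dominating $A$. If $a\in V$, then $g\in1+xV$ is a unit of $V$, contrary to $v_\pi(g)\neq0$. So $1/a$ lies in the maximal ideal of $V$.

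Thus $1/a\in A_{(\pi)}$, and its residue $e\in\kappa$ lies in the maximal ideal of every such $\bar V$. The intersection of the rings $\bar V$ is the integral closure of $A/\pi$. Hence $(A/\pi)[e]$ is a domain finite over $A/\pi$. It is therefore a henselian local ring, and $e$ is a non-unit in it. It follows that $1+e\in\kappa^{*\ell}$.

If $v_\pi(g)<0$, then (1) gives $v_\pi(g)=\ell\,v_\pi(ab)$, so $\pi^{v_\pi(g)}$ is a norm.

If $v_\pi(g)>0$, reducing (1) modulo $\pi$ shows that $x\in\kappa^{*\ell}$. Then $\pi$ is a norm up to a unit. When $\pi$ is a distinguished polynomial, it is the norm of the minimal polynomial of $y\in\kappa$ over $k_0((\xi))\subset\kappa$. In general, sending $\xi$ to an $\ell$-th root of $x$ gives a map $A[\xi]\to\kappa$ whose kernel is a height-one prime of residue degree one over $\pi$. The ring $A[\xi]$ is regular local, so this prime is principal, and the norm of a generator is $\pi$ times a unit.

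*The unit.* We have shown that $g$ is a norm times some $\varepsilon\in A^*$. Since $g\in\mathcal N_w$, fact (N) shows that the residue of $\varepsilon$ is an $\ell$-th power. By Hensel's lemma $\varepsilon$ is an $\ell$-th power, hence a norm.

*Part 2.* If $v_\pi(b)\le-2$, then $v_\pi(g)=2(\ell-1)+\ell v_\pi(b)$, which is not divisible by $\ell$. So $g\notin\mathcal N_{w_\pi}$, contradicting (N).

*Part 3.* If $v(b)<0$, then $g\in a^{\ell-1}(1+a)\,\mathcal N_v$. By (N), the function $\bar a^{\ell-1}(1+\bar a)$ is an $\ell$-th power. But it has a zero of order $2(\ell-1)$. ∎

## 4. A Tate curve over $R$

Put $h=y^2+xy-x^3$ and consider
$$
E:\ Y^2+XY=X^3+h,\qquad P_1=(x,y).
$$
The discriminant is $-h(1+432h)$. Write $T(P)=1/X(P)$. Whenever $T(P)$ occurs in a formula, the conditions $P\ne O$ and $X(P)\ne0$ are understood to be part of the formula. Note that $T(-P)=T(P)$.

### 4.1. Uniformization

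We recall Tate's theorem [Ta]. There are series $a_4\in q\mathbb Z[[q]]$ and $a_6\in-q+q^2\mathbb Z[[q]]$ with the following property. Let $L$ be a complete discretely valued field and $q\in L$ with $0<|q|<1$. Put $s_1=\sum_{n\geq1} nq^n/(1-q^n)$. Then
$$
c\longmapsto\Big(\sum_{j\in\mathbb Z}\frac{q^jc}{(1-q^jc)^2}-2s_1,\ \ \sum_{j\in\mathbb Z}\frac{(q^jc)^2}{(1-q^jc)^3}+s_1\Big)
$$
is an isomorphism from $L^*/q^{\mathbb Z}$ onto the group of $L$-points of $Y^2+XY=X^3+a_4X+a_6$.

We normalize this equation. By Hensel's lemma, the polynomial $Y^2+XY-X^3-a_4X$ has a critical point $(X_0,Y_0)$ with coordinates in $q\mathbb Z[[q]]$. Choose $\sigma\in q\mathbb Z[[q]]$ with $\sigma^2+\sigma=3X_0$, and put $\mu=1+2\sigma$. The substitution
$$
(X,Y)\mapsto(\mu^2X+X_0,\ \mu^3Y+\sigma\mu^2X+Y_0)
$$
is the identity modulo $q$. It turns the equation into $Y^2+XY=X^3+\eta(q)$ with $\eta\in-q+q^2\mathbb Z[[q]]$. Let $\phi$ be Tate's map in the new coordinates.

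Take $q=st$ and $c=s$. The coordinates of $\phi(s)$ lie in $\mathbb Z[[s,t]]$ and have linear parts $s+t$ and $-t$. This substitution is invertible over $\mathbb Z$. So there are $s,t\in R$ with
$$
\mathfrak m=(s,t),\qquad x\equiv s+t \pmod{\mathfrak m^2},\qquad \phi(s)=P_1 .
$$
Then $\eta(st)=h$. Hence $E$ is the Tate curve with parameter $q=st$ over the completion of $K$ at any discrete valuation dominating $R$.

From now on $\phi$ refers to the completion $\widehat K$ at $v$. Put $u=s/t$, so that the residue field of $\widehat K$ is $k(u)$. Let
$$
M=R^*s^{\mathbb Z}t^{\mathbb Z},\qquad \chi(z)=\frac z{(1-z)^2}=\chi(1/z).
$$
For $c\in M$, the tails of Tate's series converge in $R$, so $\phi(M)\subset E(K)$. For $c\in M\setminus q^{\mathbb Z}$ and all large $J$ we have
$$
\mu^2X(\phi(c))\in\sum_{|j|\le J}\chi(q^jc)+qR.\tag{2}
$$
We will often use that, for any valuation $w$,
$$
w(z)\ne0\ \Longrightarrow\ w(\chi(z))>0.\tag{3}
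$$

**Proposition 3.** *$E(K)=\phi(M)$. Consequently $\nu(\phi(\varepsilon s^it^j))=i-j$, for $\varepsilon\in R^*$, defines a homomorphism $\nu:E(K)\to\mathbb Z$ with $\nu(P_1)=1$.*

*Proof.* Let $P=\phi(c)\in E(K)$, with $c\in\widehat K^*$. Let $N$ range over the positive integers invertible in $k$.

The ring $R_N=R[s^{1/N},t^{1/N}]$ is complete regular local with residue field $k$. Its fraction field $K_N$ has degree $N^2$ over $K$. Its order valuation extends $v$ with ramification index $N$ and residue field $k(u^{1/N})$. Thus $[K_N\widehat K:\widehat K]=N^2$, and $K_N\cap\widehat K=K$.

*Step 1: every $Q$ with $NQ=P$ is defined over $K_{N^2}$.* The $N$-torsion points are $\phi(\zeta q^{j/N})$ with $\zeta^N=1$. They are defined over $K_N$, again because the tails of the series converge in $R_N$. So $K_N(Q)/K_N$ is a Kummer extension of exponent dividing $N$.

At every height-one prime of $R_N$ other than $(s^{1/N})$ and $(t^{1/N})$, the curve has good reduction and $N$ is invertible. The extension is therefore unramified there. Since $R_N$ is factorial and its units are $N$-th powers, the extension is generated by $N$-th roots of monomials in $s^{1/N},t^{1/N}$. This proves the claim.

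*Step 2: we may assume $v(c-1)>0$.* By Step 1, $c=d^Nq^j$ for some $d\in K_{N^2}\widehat K$ and $j\in\mathbb Z$. Let $c_0\in k(u)$ be the residue of $c/t^{v(c)}$. Since $q=t^2u$, we get $c_0=d_0^Nu^j$ with $d_0\in k(u^{1/N^2})$.

The extension $k(u^{1/N^2})/k(u)$ is unramified outside $0,\infty$. So the order of $c_0$ at every point of $k^*$ is divisible by $N$. This holds for all $N$, hence $c_0\in k^*u^{\mathbb Z}$. Dividing $c$ by an element of $M$, we may assume $v(c-1)>0$. We may also assume $c\ne1$.

*Step 3: $P\in NE(K)$ for all $N$.* By Hensel's lemma, $c$ has an $N$-th root in $\widehat K$. Its image under $\phi$ is defined over $K_{N^2}\cap\widehat K=K$.

*Step 4: $T=T(P)$ lies in $R$.* We have $v(T)>0$, so $1/T\notin R$. If also $T\notin R$, then $T=f/g$ with coprime $f,g\in\mathfrak m$. In $R[T]\cong R[Z]/(gZ-f)$, the ideal $\mathfrak mR[T]$ is a height-one prime with quotient $k[Z]$. By the Krull–Akizuki theorem there is a discrete valuation $w$ of $K$, dominating $R$, such that $\bar T$ is transcendental over $k$ and the residue field is finite over $k(\bar T)$.

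Let $c_w$ be a Tate parameter of $P$ in the completion at $w$, with $0\le w(c_w)<w(q)$. Since $w(X(P))=0$, Tate's series and (3) give $w(c_w)=0$ and $\bar T=\bar c_w+\bar c_w^{-1}-2$. So $\bar c_w$ is nonconstant.

By Step 3, we can write $c_w=d^Nq^j$ in this completion. If $N$ is prime to $w(q)$, then $N\mid j$, so $\bar c_w$ is an $N$-th power. A nonconstant element of a function field cannot be an $N$-th power for infinitely many $N$. Hence $T\in R$.

*Step 5: $c\in R^*$.* Put $\tau=X(P)/Y(P)$. The equation of $E$ gives $T(1+\tau)=\tau^2(1+hT^3)$. So $\tau$ is integral over $R$ and $v(\tau)>0$. Thus $\tau\in\mathfrak m$.

By Tate's formulas, $(1-c)^2X$ and $(1-c)^3Y$ are series in $\mathbb Z[[q,c-1]]$ with constant term $1$. So $\tau$ is $1-c$ times such a series. Inverting, $c-1$ is an integral power series in $q,\tau$ without constant term. Hence $c\in1+\mathfrak m$. ∎

### 4.2. Multiples of $P_1$

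By (2) and (3) applied to $v_t$, for $n\ne0$ the value $T(nP_1)$ is defined, and
$$
T(nP_1)\equiv s^n+s^{-n}-2\pmod{tR_{(t)}}.\tag{4}
$$

**Lemma 4.** *Let $P$ be a nonzero multiple of $P_1$, and let $V$ be a valuation ring of $F$ which dominates $A$ and contains $T(P)$. For every integer $r\neq0$ and every prime number $p$,*
$$
\frac{T(rP)}{T(P)}\in r^2+T(P)V,\qquad T(pP)\equiv T(P)^p\pmod{(h,p)V}.
$$

*Proof.* We may take $r>0$. On the curve $Y^2+XY=X^3+H$ we have $X(rP)=\Phi_r/\Psi_r$, with $\Phi_r,\Psi_r\in\mathbb Z[H,X]$ coprime over $\mathbb Q(H)$ and with leading terms $X^{r^2}$ and $r^2X^{r^2-1}$ [Si, Exercise 3.7].

A root of $\Phi_r$ in a finite extension of $\mathbb Q((H))$ is the abscissa of a point $Q$ with $X(rQ)=0$. Then $rQ$ reduces to the node $(0,0)$. So does $Q$, because the points with nonsingular reduction form a group [Si, VII.2.1]. Thus all roots of $\Phi_r$ have positive valuation, and $\Phi_r\equiv X^{r^2}\pmod H$.

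Writing $T=T(P)$, we obtain integer polynomials $\alpha_r,\beta_r$, depending only on $r$, with
$$
T(rP)=T\,\frac{r^2+T\alpha_r(h,T)}{1+hT\beta_r(h,T)} .
$$
This gives the first assertion.

Put $D_p(T)=T(p^2+T\alpha_p(0,T))$, so that $T(pP)\equiv D_p(T)\pmod{hV}$. Applying (4) with $R=\overline{\mathbb Q}[[x,y]]$ gives $D_p(s+s^{-1}-2)=s^p+s^{-p}-2$. Hence $D_p(T)\equiv T^p\pmod p$. ∎

## 5. Proof of Theorem A

We construct the formula $\mathrm{Sq}$ of Lemma 1. Put $\theta=T(2P_1)$.

Let $P\in E(K)$ with $2P\ne O$, and let $n=\nu(P)$. Since $s^2/q=u$, we have $2P=\phi(c)$ with $c=\varepsilon u^n$ and $\varepsilon\in R^*$. By (2) and (3),
$$
T(2P)=\frac{\mu^2(1-c)^2}{c+(1-c)^2r},\tag{5}
$$
where $r$ has positive value for every valuation dominating $R$ for which $u$ is a unit. In particular, $T(2P)$ is $v$-integral, with residue
$$
\lambda u^n+\lambda^{-1}u^{-n}-2,\qquad\lambda\in k^*.\tag{6}
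$$
For $P=P_1$ we have $c=u$, and $\bar\theta=(u-1)^2/u$.

### 5.1. The case $\operatorname{char}k=0$

Put $\rho(P)=T(2P)/\theta$. Let $S(P,P')$ be the conjunction of
$$
I(\theta,\rho(P)),\qquad I(\theta,\rho(P')),\qquad I\big(\theta,(\rho(P')-\rho(P)^2)/\theta\big).
$$

Let $n\ne0$. By Lemma 4, $\rho(nP_1)\in n^2+\theta V$ whenever $V$ dominates $A$ and contains $\theta$. So $S(nP_1,n^2P_1)$ holds in $F$, by Proposition 2(1).

Conversely, suppose $S(P,P')$ holds in $K$. Put $n=\nu(P)$ and $m=\nu(P')$. The prime $\pi=s-t=t(u-1)$ is transversal, and $u$ is a $w_\pi$-unit. So (5) gives $v_\pi(\theta)=2$.

By Proposition 2(2), $v_\pi(T(2P))\ge1$. Hence $c\equiv1$ modulo $\pi$ in (5), and $\varepsilon=1+\pi\gamma$ for some $\gamma\in R$. Modulo $\pi R_{(\pi)}$ we get
$$
\frac{c-1}{u-1}=\varepsilon\,\frac{u^n-1}{u-1}+t\gamma\equiv n+t\gamma,
\qquad\text{so}\qquad \rho(P)\equiv(n+t\gamma)^2 .
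$$
Likewise $\rho(P')\equiv(m+t\gamma')^2$ with $\gamma'\in R$.

The third condition gives $v_\pi(\rho(P')-\rho(P)^2)\ge1$. Thus $(m+t\gamma')^2=(n+t\gamma)^4$ in $R/\pi$. Reducing to $k$ gives $m=\pm n^2$.

Define $\mathrm{Sq}(P,P')$ to be $S(2P+P_1,\,4P'+4P+P_1)$. It holds for $(nP_1,n^2P_1)$ for every $n$. It implies $4m+4n+1=\pm(2n+1)^2$, and the minus sign is impossible modulo $4$. So $m=n^2$, as required.

### 5.2. The case $\operatorname{char}k=p>0$

Here $p\in\mathfrak m\cap A=(x,y)A$. Write $n\sim m$ if $m=\pm p^jn$ for some $j\in\mathbb Z$. Define
$$
\begin{aligned}
\mathrm{Div}(P,P')&:\quad I\big(T(3P),\,T(3P')/T(3P)\big),\\
\mathrm{Fr}(P,P')&:\quad \exists z\ \ I(\theta,f^2/h),\quad\text{where } f=T(2P')-T(2P)-z^p+z .
\end{aligned}
$$

**Lemma 5.** *If $n\mid m$ and $m\ne0$, then $\mathrm{Div}(nP_1,mP_1)$ holds in $F$. If $\mathrm{Div}(P,P')$ holds in $K$ and $\nu(P)\ne0$, then $\nu(P)\mid\nu(P')$.*

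*Proof.* The first assertion follows from Lemma 4 and Proposition 2(1).

For the second, change the sign of $P$ if necessary, and write $3P=\phi(\varepsilon s^n)$ and $3P'=\phi(\varepsilon's^m)$ with $n\ge3$. We must show $n\mid m$.

The prime $\pi=t-\varepsilon s^{n-1}$ is transversal, with $w_\pi(s)=(0,1)$ and $w_\pi(q)=(0,n)$. In the sum (2) for $3P$, the term $j=-1$ has a double pole along $\pi$, because $1-q^{-1}\varepsilon s^n=\pi/t$. The other terms are $v_\pi$-integral by (3). So $v_\pi(T(3P))=2$.

If $n\nmid m$, then $w_\pi(q^j\varepsilon's^m)\ne0$ for all $j$. By (2) and (3), $v_\pi(X(3P'))\ge0$. Then $v_\pi(T(3P')/T(3P))\le-2$, contradicting Proposition 2(2). ∎

**Lemma 6.** *If $n\ne0$ and $j\ge0$, then $\mathrm{Fr}(nP_1,p^jnP_1)$ holds in $F$. If $\mathrm{Fr}(P,P')$ holds in $K$, then $\nu(P)\sim\nu(P')$.*

*Proof.* For the first assertion, take $z=\sum_{0\le i<j}T(2p^inP_1)$. Let $V$ dominate $A$ and contain $\theta$. By Lemma 4, all terms of this sum lie in $V$, and $z^p-z$ telescopes modulo $(h,p)V$. So $f\in(h,p)V\subset(x,y)V$.

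The duplication formula reads
$$
\theta=\frac{4x^3+x^2+4h}{x^4-8hx-h}.
$$
It gives $x^2(1+4x-\theta x^2)\in hV$, so $x^2\in hV$. If $y\notin xV$, then $hV=y^2V$ by the definition of $h$. In either case $(x,y)^2V\subset hV$. Thus $f^2/h\in V$, and Proposition 2(1) applies.

Conversely, suppose $\mathrm{Fr}(P,P')$ holds in $K$. Put $n=\nu(P)$ and $m=\nu(P')$. Proposition 2(3) gives $v(f)>0$. So $z$ is $v$-integral, and by (6),
$$
\lambda'u^m+\lambda'^{-1}u^{-m}-\lambda u^n-\lambda^{-1}u^{-n}=\bar z^p-\bar z\quad\text{in }k(u).
$$
Since $k$ is perfect, we may change $\bar z,\lambda,\lambda'$ so as to replace $m,n$ by the prime-to-$p$ parts of $|m|,|n|$, with $0$ left unchanged. If these differ, the left side has a pole at infinity of order prime to $p$. This is impossible for $\bar z^p-\bar z$. ∎

The next lemma is a variant of an argument of Denef [De2].

**Lemma 7.** *For integers $n,m$, consider the following conditions on integers $g,g'$:*
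$$
\begin{gathered}
g\in p^3\mathbb Z,\qquad g'\in p\mathbb Z,\qquad 1\sim g,\qquad 1\sim g',\qquad g+1\sim g'+g,\\
2pn+1\mid g-1,\qquad 2pn-1\mid g-1,\qquad 2pm+1\mid g-1,\qquad g-n\mid g'-m .
\end{gathered}
$$
*If $m=n^2$, they hold with $g=p^i$ and $g'=p^{2i}$ for arbitrarily large $i$. Conversely, they imply $m=n^2$, even if each divisibility is assumed only when its divisor is nonzero.*

*Proof.* The first assertion holds because $p$ is invertible modulo each of $2pn+1$, $2pn-1$ and $2pm+1$.

Conversely, we have $g=\pm p^i$ and $g'=\pm p^j$ with $i\ge3$ and $j\ge1$. If $j\le i$, then $g+1$ divides the nonzero integer $1+g/g'$. This is impossible, because $1+|g|/2<|g|-1$.

So $j>i$. Comparing prime-to-$p$ parts gives $g'/g+1=\pm(g+1)$. Since $|g+2|$ is not a power of $p$, the sign is $+$. Hence $g'=g^2$.

The first three divisors are odd, and the first two are coprime. Therefore $16n^2\le|g|+2$ and $4|m|\le|g|+2$. It follows that
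$$
|n^2-m|+|n|\le2n^2+|m|\le\tfrac38(|g|+2)<|g| .
$$
So $|g-n|>|n^2-m|$, and in particular $g-n\neq0$. Now $g-n$ divides $g^2-m$, hence divides $n^2-m$. Thus $m=n^2$. ∎

Define $\mathrm{Sq}$ by translating the conditions of Lemma 7 to points of $E$, with $g,g'$ existentially quantified. Use the group law for the first two conditions and for linear expressions, $\mathrm{Fr}$ for $\sim$, and $\mathrm{Div}$ for the four divisibilities. For large $i$, the integers $g-1$ and $g^2-n^2$ are nonzero. Lemmas 5–7 then give both hypotheses of Lemma 1.

This proves the first assertion of Theorem A in all cases. For the second, write the unknowns as fractions with a common denominator, clear it, and require it to be nonzero. ∎

## 6. Proof of Theorem B

We may assume that $k$ is algebraically closed. Put $K=k((x,y))$. Geometrically, we blow up twice and work where the two exceptional curves meet. Each of these curves supplies a copy of $\mathbb Z$.

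Let $C$ be the elliptic curve $W^2=U^3+U^2+U$. Its $j$-invariant $2048/3$ is not an algebraic integer, so $\operatorname{End}C=\mathbb Z$.

Let $B=k[[\omega_1,\omega_2]]$. Define $u_i=\omega_i^2+\cdots\in k[[\omega_i^2]]$ by requiring that $Q_i=(u_i,\omega_i)$ lie on $C$. Embed $k[[x,y]]$ in $B$ by
$$
x=u_1u_2,\qquad y=u_1^2u_2 .
$$
Then $u_1=y/x$ and $u_2=x^2/y$. Put $L=K(\omega_1,\omega_2)\subset\operatorname{Frac}B$. The sign changes $\sigma_i:\omega_i\mapsto-\omega_i$ fix $K$, so $[L:K]=4$. Using the basis $1,\omega_1,\omega_2,\omega_1\omega_2$, existential statements about $F(\omega_1,\omega_2)$ become formulas over $F$, uniformly for $\overline{\mathbb Q}(x,y)\subset F\subset K$.

Since $x^ay^b=u_1^{a+2b}u_2^{a+b}$, the ring $k[[x,y]]$ lies in both $k[u_1][[u_2]]$ and $k[u_2][[u_1]]$. Hence
$$
L\subset k(u_1,\omega_1)((\omega_2))\quad\text{and}\quad L\subset k(u_2,\omega_2)((\omega_1)).\tag{7}
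$$

We also have $C(\operatorname{Frac}B)=C(B)$. Indeed, a rational map from $\operatorname{Spec}B$ to $C$ becomes a morphism after finitely many blow-ups of closed points. The exceptional curves are rational, so the morphism contracts them and descends to $\operatorname{Spec}B$.

For $\{i,j\}=\{1,2\}$ put
$$
G_i=\{P\in C(L):\ \sigma_iP=-P,\ \sigma_jP=P\}.
$$
This is the group of $K$-points of the quadratic twist of $C$ by $\omega_i^2\in\mathbb Q(x,y)$. It contains $Q_i$.

A point $P\in G_i$ reduces modulo $\omega_i$ to a $2$-torsion point. So for $P\in G_1+G_2$, the point $2P$ reduces to $O$ at the closed point of $B$. Let $\tau(P)\in(\omega_1,\omega_2)B$ be the value at $2P$ of the local parameter $U/W$ at $O$. The linear part of $\tau(P)$ is additive in $P$, by the formal group law. Since doubling is étale, the linear part of $\tau(Q_i)$ is $\kappa\omega_i$ for some $\kappa\ne0$.

**Lemma 8.** *For $P\in G_i$, the linear part of $\tau(P)$ is $\nu_i(P)\kappa\omega_i$, where $\nu_i:G_i\to\mathbb Z$ is a homomorphism with $\nu_i(Q_i)=1$.*

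*Proof.* Take $i=1$; the other case is the same. We have seen that $\tau(P)\equiv0\pmod{\omega_1}$. By (7), the reduction of $P$ modulo $\omega_2$ is defined over $k(u_1,\omega_1)$, the function field of $C$. It is therefore a morphism $C\to C$, and so equals $nQ_1+P_0$ with $n\in\mathbb Z$ and $P_0\in C(k)$. Evaluating at the closed point gives $2P_0=O$. Hence $\tau(P)\equiv\tau(nQ_1)\pmod{\omega_2}$. ∎

For $P,P'\in G_1+G_2$, write $P\parallel P'$ if the equation
$$
Z_0^2=\tau(P)Z_1^2+\tau(P')Z_2^2
$$
has a nonzero solution in $L$.

If $P\parallel P'$, the linear parts of $\tau(P)$ and $\tau(P')$ are linearly dependent. Otherwise these two elements would form a regular system of parameters of $B$. For the associated lexicographic valuation, the nonzero terms of the equation would then have distinct values modulo $2$, which is impossible.

Conversely, let $P=aQ_1+bQ_2$ and $P'=a'Q_1+b'Q_2$ with $ab'=a'b$. Both are multiples of one point of $\mathbb ZQ_1+\mathbb ZQ_2$. The coordinates of that point generate a field of transcendence degree at most one over $\overline{\mathbb Q}$, and this field contains $\tau(P)$ and $\tau(P')$. By Tsen's theorem the equation has a nonzero solution in it, hence in $\overline{\mathbb Q}(x,y,\omega_1,\omega_2)$.

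For $P,P'\in G_1$, let $\mathrm{Sq}(P,P')$ say that there are $H,H'\in G_2$ with
$$
(Q_1+Q_2)\parallel(P+H),\qquad (Q_1+Q_2)\parallel(P'+H'),\qquad (Q_1+H)\parallel(P+H').
$$
For $(P,P')=(nQ_1,n^2Q_1)$, this holds over $\overline{\mathbb Q}(x,y)$ with $H=nQ_2$ and $H'=n^2Q_2$.

Suppose it holds over $K$, and put $n=\nu_1(P)$ and $m=\nu_1(P')$. The first two conditions give $\nu_2(H)=n$ and $\nu_2(H')=m$. The third says that $(1,n)$ and $(n,m)$ are dependent, so $m=n^2$. Lemma 1 now proves Theorem B. ∎

## 7. Proofs of the corollaries

*Proof of Corollary C.* (1) Choose a point $a$ of the open set with $a_1,a_2$ algebraic. Let $x\in\mathbb Z[z_1]$ and $y\in\mathbb Z[z_2]$ be the minimal polynomials of $a_1$ and $a_2$. Then $x,y,z_3-a_3,\dots,z_n-a_n$ are local coordinates at $a$. Taylor expansion embeds the field of meromorphic functions in $k((x,y))$, where $k=\operatorname{Frac}\mathbb C[[z_3-a_3,\dots,z_n-a_n]]$. Theorem B applies.

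(2) Take $x=z_1$ and $y=z_2$, and let $D^*$ be the equation supplied by Lemma 1 and §6. Write its unknowns as fractions with a common denominator $g$, and clear denominators. Add new unknowns and the equations
$$
b_i^2=a_i^3-a_i\quad(i=1,2),\qquad 1=gg_0+(z_1-a_1)g_1+(z_2-a_2)g_2 .
$$
In an entire solution the $a_i$ are constant, by Picard's theorem that a punctured elliptic curve receives no nonconstant holomorphic map from $\mathbb C$. Hence $g\ne0$, so $D^*$ has a meromorphic solution, and $D$ is solvable.

If $D$ is solvable, then $D^*$ has a solution in $\overline{\mathbb Q}(z_1,z_2)$. Take polynomial numerators and a polynomial denominator $g$, and choose constants with $g(a_1,a_2)\ne0$. The added equations then have polynomial solutions.

On a connected Stein manifold, choose global holomorphic functions $x,y$ that are part of a coordinate system at some point. Theorem B applies to the fraction field of the ring of holomorphic functions. By [MB], the nonzero elements of this ring form a positive-existential set, with finitely many parameters. So denominators can again be cleared. ∎

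*Proof of Corollary D.* By [La, BDLD], one can compute from $f$ and $i$ an integer $\beta\geq i$ such that every solution of $f=0$ modulo $(x,y)^\beta$ agrees modulo $(x,y)^i$ with an exact solution.

Suppose $b$ were computable, and take $i=b(f,g)+1$. Then $f=0$, $g\ne0$ would be solvable exactly when some $Z$ satisfies $f(Z)\in(x,y)^\beta$ and $g(Z)\notin(x,y)^i$. This is a decidable condition on finitely many coefficients in $k$, contradicting Theorem A. ∎
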